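\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title[Sup-norms on ${\rm PGL}(n)$ via neighbouring lattices]{Sup-norms of automorphic forms on ${\rm PGL}(n)$ via neighbouring lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Blomer and Maga proved a subconvex bound for the restriction of an $L^2$-normalized Hecke--Maa{\ss} cusp form $F$ for $\Gamma_0(N)\subseteq \SL_n(\Z)$ to a compact set $\Omega$. We give a short proof of their theorem in which the counting problem is solved by Dirichlet's approximation theorem and Kneser's neighbouring lattices. It needs no temperedness assumption and gives $\|F|_\Omega\|_\infty\ll_\Omega(\log 2N)^{1/2}(1+\lambda_F)^{n(n-1)/8-\delta}$ with $\delta=1/(12n^4)$, where $\lambda_F$ is the Laplace eigenvalue.
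\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}

Let $X$ be a locally symmetric space and $F$ an $L^2$-normalized joint eigenfunction of its invariant differential operators, with large Laplace eigenvalue $\lambda_F$. On every compact set $\Omega\subseteq X$ one has Sarnak's convexity bound \cite{Sa}
\begin{equation}\label{convex}
\|F|_\Omega\|_\infty\ll_\Omega\lambda_F^{(\dim X-\operatorname{rank}X)/4}.
\end{equation}
Compactness matters here, because cusp forms of high rank have much larger peaks near the cusps \cite{BT}. If $X$ is arithmetic and $F$ is also a Hecke eigenfunction, one would like to lower the exponent in \eqref{convex}. Such a subconvex bound limits the concentration of $F$ at a point, and in this sense it is a companion of quantum unique ergodicity \cite{RS}.

Iwaniec and Sarnak \cite{IS} obtained a saving of $1/24-\varepsilon$ on arithmetic surfaces by the amplification method. In higher rank the method was carried out for ${\rm Sp}_4(\Z)$ \cite{BP}, for $\SL_3(\Z)$ \cite{HRR} and for $\SL_4(\Z)$ \cite{BM1}, and then by Blomer and Maga \cite{BM2} for $\Gamma_0(N)\subseteq\SL_n(\Z)$ and all $n$. Gillman \cite{Gi} made their argument explicit and found a saving $\gg n^{-cn^6}$. Maga and Z\'abr\'adi \cite{MZ} adapted it to ${\rm PGL}_n(\Z[i])$, in a version that needs no Linnik-type theorem. Marshall \cite{Ma} gave a different proof, valid for most quasi-split groups. Savings polynomial in the degree are known for division algebras of prime degree \cite{To}, and non-spherical forms on ${\rm GL}(n)$ have recently been treated in \cite{BHMM2}.

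The purpose of this note is to give a short and elementary proof of the theorem of Blomer and Maga. Write $\mathcal H_n={\rm PGL}_n(\R)/{\rm PO}_n\cong\SL_n(\R)/{\rm SO}_n$. Let $\Gamma=\Gamma_0(N)$ consist of the matrices in $\SL_n(\Z)$ whose last row is $(0,\dots,0,*)$ modulo $N$. The proof applies without change if $*$ is required to be $1$. We use the invariant measure that gives $\Gamma\backslash\mathcal H_n$ the volume $[\SL_n(\Z):\Gamma]$. For a spectral parameter $\mu=(\mu_1,\dots,\mu_n)$ put
$$\beta(\mu)=\prod_{1\le j<k\le n}(1+|\mu_j-\mu_k|).$$

\begin{theorem}\label{thm1}
Let $n\ge2$ and let $\Omega\subseteq\mathcal H_n$ be compact. Let $F$ be an $L^2$-normalized Hecke--Maa{\ss} cusp form for $\Gamma_0(N)$ with spectral parameter $\mu$ and Laplace eigenvalue $\lambda_F$. Then for all $z\in\SL_n(\Z)\Omega$ we have
\begin{equation}\label{main}
F(z)\ll(\log 2N)^{1/2}\,\beta(\mu)^{1/2}\,(1+\|\mu\|)^{-\frac1{6n^4}},
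\end{equation}
and in particular
\begin{equation}\label{main2}
F(z)\ll(\log 2N)^{1/2}\,(1+\lambda_F)^{\frac{n(n-1)}8-\frac1{12n^4}}.
\end{equation}
The implied constants depend only on $n$ and $\Omega$.
\end{theorem}

Every compact subset of $\Gamma\backslash\mathcal H_n$ is covered by some $\Omega$, and $1+\lambda_F\asymp\lambda_F$ if $F$ is tempered at infinity. Thus \eqref{main2} contains \cite[Theorem 1]{BM2}.\footnote{We refer to the arXiv version of May 2014. The exponent $n(n+1)/8$ in its Theorem 1 is a misprint for the smaller exponent $n(n-1)/8$ of its abstract. That version assumes temperedness; it is known that this can be avoided, see e.g.\ \cite{Ma}.} Moreover, the right hand side of \eqref{main} is $\ll N^\varepsilon\beta(\mu)^{1/2-1/(3n^6)}$, so we also recover the refinement near the walls of the Weyl chambers stated there. We have not tried to optimize the saving, but to our knowledge no saving polynomial in $1/n$ was available in this setting.

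\subsection{Counting techniques}

Amplification bounds $F$ at a point in terms of the number of matrices $\gamma$, coming from Hecke operators, that almost fix this point. If the point corresponds to the positive definite matrix $Q$, the condition reads
\begin{equation}\label{almost}
\gamma Q\gamma^\top\approx(\det\gamma)^{2/n}Q.
\end{equation}
Two things make this hard to exploit: $Q$ is an arbitrary real matrix, and the factor $(\det\gamma)^{2/n}$ is usually irrational. In \cite{BM2}, and likewise in \cite{Gi,MZ}, they are dealt with by linear algebra with height bounds over number fields, the linear independence of radicals, and two nested recursions over ranges of primes. The matrices are then counted column by column. In \cite{Ma} the matrices are placed in an algebraic subgroup, using complexity bounds for algebraic sets, and counted in Bruhat--Tits buildings. We replace all of this by three steps.

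Step 1: We amplify only with Hecke operators whose determinant is an $n$-th power. This is possible because the normalized eigenvalues at $p^n,p^{2n},\dots,p^{n^2}$ cannot all be small (Lemma \ref{amp}). After scaling, every $\gamma$ lies in $\SL_n(\Q)$, and the irrational factor is gone.

Step 2: By Dirichlet's theorem some multiple $tQ$ is very close to an integral matrix $S$. If \eqref{almost} holds with a small enough error, then $\gamma S\gamma^\top-S$ is a rational matrix whose entries are smaller than the reciprocal of their common denominator. Hence it vanishes (Lemma \ref{exchange}). The matrix $S$ is chosen before the primes of the amplifier, so we may leave out the few primes that divide $\det S$.

Step 3: We count the lattices $\Z^n\gamma$ instead of the matrices $\gamma$. They are integral with respect to $S$, and each is joined to $\Z^n$ by a chain of neighbours in the sense of Kneser. A lattice has only $O(p^{n-2})$ neighbours at $p$, against about $p^{n-1}$ sublattices of index $p$. This factor $p$ is the source of the saving (Lemma \ref{kneser} and Proposition \ref{count}).

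The idea of exchanging $Q$ for a rational form that is preserved exactly is due to Blomer and Maga \cite{BM2}. Omitting a set of bad primes that depends on the point, and reducing the count to a local one, are features of Marshall's proof \cite{Ma}; Step 3 can be seen as an elementary case of his estimates in buildings. Neighbours were introduced in \cite{Kn}, see \cite{Vo} for a survey. Diophantine approximation of the point appears, in the level aspect for $n=2$, in \cite{BH}. Our contribution is the observation that Step 1 reduces the exchange to the box principle, and that a single count of neighbours then suffices.

Beyond these steps we use only textbook results: the basic theory of the spherical transform, the Euler factor of the Hecke series, van der Corput's lemma and Chebyshev's lower bound for the number of primes. In particular, we need neither the spectral decomposition of $L^2(\Gamma\backslash\mathcal H_n)$ nor formulae for products of double cosets.

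\section{The amplified pre-trace inequality}

Let $G=\SL_n(\R)$ and $K={\rm SO}_n$, and normalize the Haar measure by $\operatorname{vol}(\SL_n(\Z)\backslash G)=1$. We regard $F$ as a function on $G$ and $\Omega$ as a compact subset of $G$. From now on implied constants may depend on $n$ and $\Omega$. Let $\mathfrak a$ be the space of real diagonal matrices of trace zero with the Euclidean norm, and put $d(x)=\|H\|$ for $x\in K\exp(H)K$, $H\in\mathfrak a$.

We recall some standard facts from \cite[Chapter IV]{He}. For $\xi\in\mathfrak a^*_{\mathbb C}=\{\xi\in\mathbb C^n:\sum\xi_j=0\}$ the spherical function is
\begin{equation}\label{HC}
\varphi_\xi(x)=\int_K\prod_{j=1}^{n-1}\Delta_j(k^\top x^\top xk)^{(i(\xi_j-\xi_{j+1})-1)/2}\,dk,
\end{equation}
where $\Delta_j$ is the upper left $j\times j$ minor. It is symmetric in $\xi_1,\dots,\xi_n$. The spherical transform $\tilde\psi(\xi)=\int_G\psi\varphi_\xi$ of $\psi\in C_c^\infty(K\backslash G/K)$ turns convolutions into products and satisfies
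\begin{equation}\label{selberg}
\int_GF(xy)\psi(y)\,dy=\tilde\psi(\mu)F(x).
\end{equation}
It is inverted by $\psi(x)=\int_{\mathfrak a^*}\tilde\psi(\xi)\varphi_{-\xi}(x)\,d_{\rm pl}\xi$, where the Plancherel measure $d_{\rm pl}\xi$ has density $\ll\beta(\xi)$. By the Paley--Wiener theorem, the Fourier transform of a smooth symmetric function on $\mathfrak a$ supported in $\|H\|\le r$ equals $\tilde\psi$ for some $\psi$ supported in $d(x)\le r$. Finally, $\varphi_\mu$ is bounded since $F$ is square-integrable, and this implies $\|\Im\mu\|\ll1$. As $\lambda_F=(n^3-n)/24+\frac12\sum\mu_j^2\ge0$, we have
\begin{equation}\label{T}
T:=1+\|\mu\|\asymp(1+\lambda_F)^{1/2},\qquad\beta(\mu)\ll T^{n(n-1)/2}.
\end{equation}

The first two lemmas are known in substance, and we prove them to keep the paper self-contained. The first is the case $G=\SL_n(\R)$ of \cite[Theorem 2]{BP}, see also \cite{MT}.

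\begin{lemma}\label{decay}
For $\xi\in\mathfrak a^*$ and $d(x)\ll1$ we have $\varphi_\xi(x)\ll(1+\|\xi\|d(x))^{-1/2}$.
\end{lemma}

\begin{proof}
The minors in \eqref{HC} are $\asymp1$, so $\varphi_\xi(x)\ll1$. We may assume that $t:=\xi_1-\xi_2\gg\|\xi\|>0$, and that $Y=x^\top x={\rm diag}(y_1,\dots,y_n)$ with $y_1-y_n\gg d(x)>0$. In \eqref{HC} we first average over right translations of $k$ by the upper left copy of ${\rm SO}_2$. Only $\Delta_1$ changes, and the inner integral is
$$\frac1{2\pi}\int_0^{2\pi}(u+v\cos\theta)^{(it-1)/2}\,d\theta.$$
Here $u\pm v\asymp1$ are the eigenvalues of the upper left $2\times2$ block of $k^\top Yk$, so that $v\ge|k_1^\top Yk_2|$ in terms of the columns $k_j$ of $k$. The second derivative of $\log(u+v\cos\theta)$ has size $\gg v$ on fixed neighbourhoods of the multiples of $\pi$. Elsewhere the first derivative has size $\gg v$ and is monotone on $O(1)$ intervals. By van der Corput's lemma the inner integral is $\ll(tv)^{-1/2}$.

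For fixed $k_1$, the average of $|k_1^\top Yk_2|^{-1/2}$ over unit vectors $k_2\perp k_1$ is
$$\ll\|Yk_1\wedge k_1\|^{-1/2}\le|(y_1-y_n)k_{11}k_{n1}|^{-1/2}.$$
Since $|k_{11}k_{n1}|^{-1/2}$ is integrable over the sphere, the lemma follows.
\end{proof}

Next comes a pre-trace inequality, cf.\ \cite[Section 3]{BHMM1} and \cite[Section 3]{Ma}. Its right hand side does not involve $N$.

\begin{lemma}\label{pretrace}
There is a constant $R>0$, depending only on $n$, such that for any finitely many points $x_i\in G$ and weights $w_i\ge0$ we have
$$\Big(\sum_iw_i|F(x_i)|\Big)^2\ll\beta(\mu)\sum_{i,j}w_iw_j\sum_{\substack{\sigma\in\SL_n(\Z)\\ d(x_i^{-1}\sigma x_j)\le R}}\big(1+T\,d(x_i^{-1}\sigma x_j)\big)^{-1/2}.$$
\end{lemma}

\begin{proof}
Fix a function in $C_c^\infty(\mathfrak a)$ whose Fourier transform $h$ is non-negative on $\mathfrak a^*$ and satisfies $h(0)=2$. The gradient of $h$ is bounded when $\Im\xi$ is bounded. Replacing $h(\xi)$ by $h(\epsilon\xi)$ with a small $\epsilon=\epsilon(n)$, we may therefore assume that $|h(\xi)-h(\Re\xi)|\le1/n!$ for $\|\Im\xi\|\le\|\Im\mu\|$. Define $\psi$ by
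$$\tilde\psi(\xi)=\sum_{\pi}h(\pi\xi-\Re\mu),$$
where $\pi$ runs over the $n!$ permutations of the coordinates. Then $\Re\tilde\psi(\mu)\ge h(0)-1=1$.

The function $f(x)=\int_G\psi(y)\overline{\psi(x^{-1}y)}\,dy$ is supported in $d(x)\le R$ for some $R=R(n)$, and $\tilde f=|\tilde\psi|^2$ on $\mathfrak a^*$. By the inversion formula, Lemma \ref{decay} and the rapid decay of $h$,
\begin{equation}\label{fbound}
f(x)\ll\int_{\mathfrak a^*}\frac{h(\xi-\Re\mu)^2\beta(\xi)}{(1+\|\xi\|d(x))^{1/2}}\,d\xi\ll\frac{\beta(\mu)}{(1+Td(x))^{1/2}}.
\end{equation}
Put $\Psi_i(y)=\sum_{\sigma\in\Gamma}\psi(x_i^{-1}\sigma y)$. Unfolding and \eqref{selberg} give
$$\int_{\Gamma\backslash G}F\Psi_i=\tilde\psi(\mu)F(x_i),\qquad\int_{\Gamma\backslash G}\Psi_i\overline{\Psi_j}=\sum_{\sigma\in\Gamma}f(x_i^{-1}\sigma x_j).$$
Choose $c_i\in\mathbb C$ with $|c_i|=w_i$ and $c_iF(x_i)\ge0$, and apply the Cauchy--Schwarz inequality to $\int F\sum c_i\Psi_i$. It remains to insert \eqref{fbound} and to enlarge $\Gamma$ to $\SL_n(\Z)$.
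\end{proof}

We turn to the Hecke operators. Vectors are rows from now on, and a lattice is a subgroup $\Z^nA$ of $\Q^n$ with $A\in{\rm GL}_n(\Q)$; its covolume is $|\det A|$. By the Hermite normal form and duality, if $m$ is a power of a prime, then
\begin{equation}\label{sub}
\text{a lattice has $O(m^{n-1})$ sublattices and overlattices of index $m$.}
\end{equation}
For $(m,N)=1$ let $\mathcal M(m)$ be the set of integral matrices of determinant $m$ that satisfy the congruence defining $\Gamma$. The map $A\mapsto\Z^nA$ identifies $\Gamma\backslash\mathcal M(m)$ with the set of sublattices of index $m$ in $\Z^n$. The normalized Hecke eigenvalues $\lambda(m)$ are given by
\begin{equation}\label{hecke}
\sum_{A\in\Gamma\backslash\mathcal M(m)}F(m^{-1/n}Ax)=m^{(n-1)/2}\lambda(m)F(x).
\end{equation}
For a prime $p\nmid N$ we have (see \cite[Theorem 3.21]{Sh})
\begin{equation}\label{euler}
\sum_{k\ge0}\lambda(p^k)X^k=\prod_{i=1}^n(1-\alpha_iX)^{-1},\qquad|\alpha_1\cdots\alpha_n|=1,
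\end{equation}
where the $\alpha_i$ are the Satake parameters at $p$. The following variant of the amplifiers of \cite{IS} and \cite[Section 4]{BM1} uses only $n$-th powers.

\begin{lemma}\label{amp}
For every prime $p\nmid N$ there is $a_p\in\{p,p^2,\dots,p^n\}$ such that $|\lambda(a_p^n)|\gg1$.
\end{lemma}

\begin{proof}
For any $\alpha\in\mathbb C^n$ write $\prod_i(1-\alpha_iX)^{-1}=\sum_kP_k(\alpha)X^k$, so that $P_k$ is a homogeneous polynomial of degree $k$. Suppose that $\alpha$ has exactly $r\ge1$ non-zero entries, say $\alpha_1,\dots,\alpha_r$. Then
$$\prod_{i=1}^r(1-\alpha_i^nX^n)\sum_{k\ge0}P_k(\alpha)X^k=\prod_{i=1}^r(1+\alpha_iX+\dots+\alpha_i^{n-1}X^{n-1})$$
has degree less than $rn$. If $P_n,P_{2n},\dots,P_{rn}$ all vanished at $\alpha$, the coefficient of $X^{rn}$ on the left would be $\pm(\alpha_1\cdots\alpha_r)^n\ne0$, which is impossible. Hence $\max_{1\le j\le n}|P_{jn}(\alpha)|$ has a positive minimum on the compact set $\max_i|\alpha_i|=1$. By homogeneity the same lower bound holds when $\max_i|\alpha_i|\ge1$, as is the case in \eqref{euler}.
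\end{proof}

We now combine Lemmas \ref{pretrace} and \ref{amp}. For prime powers $a,b$ let
$$\cX(a,b)=\{(M,\Lambda): M,\Lambda\text{ lattices of covolume }1,\ aM\subseteq\Lambda,\ bM\subseteq\Z^n\}.$$
The two inclusions have indices $a^n$ and $b^n$. Choosing first $M$ and then $\Lambda$, we obtain from \eqref{sub} that
\begin{equation}\label{trivial}
|\cX(a,b)|\ll(ab)^{n(n-1)}.
\end{equation}
The indices also show that $a^n\Lambda\subseteq aM$ and $b^n\Z^n\subseteq bM$. Thus every pair in $\cX(a,b)$ satisfies
\begin{equation}\label{sandwich}
a^nM\subseteq a^{n-1}\Lambda\subseteq M,\qquad b^nM\subseteq b^{n-1}\Z^n\subseteq M,
\end{equation}
and consequently
\begin{equation}\label{denom}
a^{n-1}b\,\Lambda\subseteq\Z^n,\qquad ab^{n-1}\Z^n\subseteq\Lambda.
\end{equation}
For $g\in\Omega$ and $\eta>0$, let $\cX_{g,\eta}(a,b)$ be the set of pairs in $\cX(a,b)$ such that $\Lambda=\Z^n\gamma$ for some $\gamma\in\SL_n(\Q)$ with $d(g^{-1}\gamma g)\le\eta$.

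\begin{lemma}\label{basic}
Let $g\in\Omega$, $\tau\in\SL_n(\Z)$ and $\eta>0$. Let $\cP$ be a non-empty set of primes $p\le L$ not dividing $N$. Then
$$|F(\tau g)|^2\ll\beta(\mu)\Bigg(\frac{L^{n^2(n-1)}}{(T\eta)^{1/2}}+\frac1{|\cP|^2}\sum_{p,q\in\cP}\frac{|\cX_{g,\eta}(a_p,a_q)|}{(a_pa_q)^{n(n-1)/2}}\Bigg).$$
\end{lemma}

\begin{proof}
Let $\cR(a)\subseteq\SL_n(\Q)$ be obtained from a set of representatives of $\Gamma\backslash\mathcal M(a^n)$ by right multiplication with $a^{-1}\tau$. The lattices $\Z^nA$ with $A\in\cR(a)$ are distinct and contained in $a^{-1}\Z^n$. By \eqref{hecke} and Lemma \ref{amp},
$$|\cP|\,|F(\tau g)|\ll\sum_{p\in\cP}a_p^{-n(n-1)/2}\sum_{A\in\cR(a_p)}|F(Ag)|.$$
Lemma \ref{pretrace} therefore gives
$$|\cP|^2|F(\tau g)|^2\ll\beta(\mu)\sum_{p,q\in\cP}(a_pa_q)^{-n(n-1)/2}\sum_{(A,B,\sigma)}\big(1+Td(g^{-1}\gamma g)\big)^{-1/2}.$$
Here $\gamma=A^{-1}\sigma B$, and the inner sum runs over the triples in $\cR(a_p)\times\cR(a_q)\times\SL_n(\Z)$ with $d(g^{-1}\gamma g)\le R$.

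To such a triple we attach the pair $(M,\Lambda)=(\Z^nB,\Z^n\gamma)$. It lies in $\cX(a_p,a_q)$, because $M=\Z^nA\gamma\subseteq a_p^{-1}\Lambda$. Each pair arises from $O(1)$ triples. Indeed, $\gamma$ lies in a fixed compact subset of $G$, and $\Lambda$ determines $\gamma$ up to left multiplication by $\SL_n(\Z)$, so there are $O(1)$ choices for $\gamma$. Then $\Z^nB=M$ and $\Z^nA=M\gamma^{-1}$ determine $B$ and $A$, and hence $\sigma$.

It follows that the triples with $d(g^{-1}\gamma g)\le\eta$ contribute $O(|\cX_{g,\eta}(a_p,a_q)|)$ to the inner sum. By \eqref{trivial} the others contribute $O((a_pa_q)^{n(n-1)}(T\eta)^{-1/2})$. Since $a_pa_q\le L^{2n}$, this proves the lemma.
\end{proof}

\section{Counting lattices}

Throughout this section $S$ is a positive definite symmetric integral matrix and $\langle x,y\rangle=xSy^\top$. No implied constant depends on $S$. We call a lattice $\Lambda$ \emph{$S$-integral} if it has covolume $1$ and $\langle\Lambda,\Lambda\rangle\subseteq\Z$. An example is $\Z^n$. The Gram matrix of an $S$-integral lattice $\Lambda$ is integral with determinant $\det S$. Hence the form is non-degenerate on $\Lambda/p\Lambda$ for $p\nmid\det S$, and by Cramer's rule
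\begin{equation}\label{cramer}
\langle x,\Lambda\rangle\subseteq\Z\quad\Longrightarrow\quad(\det S)\,x\in\Lambda\qquad(x\in\Q^n).
\end{equation}
The proof of the next lemma is Kneser's construction of neighbours \cite{Kn}.

\begin{lemma}\label{kneser}
Let $\Lambda_0$ be $S$-integral, and let $m$ be a product of $s$ primes, not necessarily distinct, none of which divides $2\det S$. Then there are at most $3^sm^{n-2}$ lattices $\Lambda$ that are $S$-integral and satisfy $[\Lambda:\Lambda\cap\Lambda_0]=m$.
\end{lemma}

\begin{proof}
If $s=0$, then $\Lambda=\Lambda_0$. Otherwise fix a prime $p\mid m$. By induction it suffices to attach to each $\Lambda$ an $S$-integral lattice $\Lambda_1$ with $[\Lambda:\Lambda\cap\Lambda_1]=m/p$, in such a way that at most $3p^{n-2}$ lattices $\Lambda_1$ occur.

Choose $v\in\Lambda$ of order $p$ modulo $\Lambda\cap\Lambda_0$. Then $x=pv$ lies in $\Lambda_0\setminus p\Lambda_0$, and $p^2\mid\langle x,x\rangle$. Put
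$$J=\{y\in\Lambda_0: p\mid\langle x,y\rangle\},\qquad\Lambda_1=J+\Z v.$$
The lattice $J$ has index $p$ in $\Lambda_0$ by non-degeneracy. It also has index $p$ in $\Lambda_1$, since it contains $pv$ but not $v$. As $\langle v,J\rangle\subseteq\Z$ and $\langle v,v\rangle\in\Z$, we conclude that $\Lambda_1$ is $S$-integral. The integrality of $\Lambda$ gives $\Lambda\cap\Lambda_0\subseteq J$. Therefore $\Lambda\cap\Lambda_1=(\Lambda\cap\Lambda_0)+\Z v$, and this has index $m/p$ in $\Lambda$.

The lattice $\Lambda_1$ depends only on the line spanned by $x$ in $\Lambda_0/p\Lambda_0$. Indeed, let $x'=cx+py$ with $p\nmid c$, $y\in\Lambda_0$ and $p^2\mid\langle x',x'\rangle$. Then $x'$ defines the same $J$. Expanding $\langle x',x'\rangle$ shows that $p\mid2c\langle x,y\rangle$, so that $y\in J$ and $J+\Z x'/p=J+\Z cv=\Lambda_1$.

These lines are points of the quadric $\langle x,x\rangle=0$ in $\mathbb P^{n-1}(\mathbb F_p)$. Projecting from a point outside the quadric, we see that it has at most $2|\mathbb P^{n-2}(\mathbb F_p)|\le3p^{n-2}$ points.
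\end{proof}

Let $\cX_S(a,b)$ be the set of $(M,\Lambda)\in\cX(a,b)$ for which $\Lambda$ is $S$-integral.

\begin{prop}\label{count}
Let $p\neq q$ be primes not dividing $2\det S$, and let $a\in\{p,\dots,p^n\}$ and $b\in\{q,\dots,q^n\}$ be powers of $p$ and $q$. Then
$$|\cX_S(a,a)|\ll a^{n(n-1)},\qquad|\cX_S(a,b)|\ll(ab)^{n(n-2)/2}.$$
\end{prop}

\begin{proof}
We sort the pairs $(M,\Lambda)$ by $m=[\Lambda:\Lambda\cap\Z^n]=[\Z^n:\Lambda\cap\Z^n]$.

If $(M,\Lambda)\in\cX_S(a,a)$, then $aM$ is a sublattice of index $a^n/m$ in $\Lambda\cap\Z^n$. Counting $\Lambda$ by Lemma \ref{kneser} and then $M$ by \eqref{sub}, we find
$$|\cX_S(a,a)|\ll\sum_{m\mid a^n}m^{n-2}(a^n/m)^{n-1}\ll a^{n(n-1)}.$$

Now let $(M,\Lambda)\in\cX_S(a,b)$. Since $a$ and $b$ are coprime, \eqref{sandwich} shows that $M=a^{n-1}\Lambda+b^{n-1}\Z^n$ is determined by $\Lambda$. The second inclusion in \eqref{denom} gives $\langle ab^{n-1}\Lambda,\Z^n\rangle\subseteq\Z$, so $(\det S)ab^{n-1}\Lambda\subseteq\Z^n$ by \eqref{cramer}. The first inclusion reads $a^{n-1}b\Lambda\subseteq\Z^n$. The two multipliers have greatest common divisor $ab$, and hence $ab\Lambda\subseteq\Z^n$. Interchanging the roles of $(\Lambda,a)$ and $(\Z^n,b)$, we also get $ab\Z^n\subseteq\Lambda$. Therefore
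$$ab(\Lambda+\Z^n)\subseteq\Lambda\cap\Z^n.$$
As $\Lambda\cap\Z^n$ has index $m^2$ in $\Lambda+\Z^n$, it follows that $m^2\mid(ab)^n$. There are $O(1)$ such $m$, and by Lemma \ref{kneser} each contributes $\ll m^{n-2}\le(ab)^{n(n-2)/2}$ lattices $\Lambda$.
\end{proof}

\section{Exchanging the quadratic form}

It remains to pass from $\cX_{g,\eta}$ to $\cX_S$.

\begin{lemma}\label{exchange}
There is a constant $C\ge2$, depending only on $n$ and $\Omega$, for which the following is true. Let $g\in\Omega$, $D\ge1$ and $\eta=(CD)^{-(n^2+n+2)}$. Then there is a positive definite symmetric integral matrix $S$ with $\det S\ll D^{n^2(n+1)}$ such that
$$\gamma S\gamma^\top=S$$
for every $\gamma\in\SL_n(\Q)$ with $d(g^{-1}\gamma g)\le\eta$ whose entries have a common denominator at most $D$.
\end{lemma}

\begin{proof}
Put $Q=gg^\top$, $r=n(n+1)/2$ and $U=(CD)^2$, so that $\eta=U^{-r-1}$. We apply Dirichlet's theorem on simultaneous approximation to the $r$ entries of $Q$ on and above the diagonal. This gives an integer $1\le t\le U^r$ and a symmetric integral matrix
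$$S=tQ+E,\qquad|E_{ij}|\le1/U.$$
The eigenvalues of $Q$ are $\asymp1$. Hence $S$ is positive definite if $C$ is large, and $\det S\ll U^{nr}$.

If $d(g^{-1}\gamma g)\le\eta$, then $\gamma=O(1)$ and $\gamma Q\gamma^\top=Q+O(\eta)$. Therefore
$$\gamma S\gamma^\top-S=t(\gamma Q\gamma^\top-Q)+\gamma E\gamma^\top-E\ll U^r\eta+U^{-1}\ll(CD)^{-2},$$
with implied constants independent of $C$. A non-zero entry of the left hand side would have absolute value at least $D^{-2}$. So all entries vanish if $C$ is large.
\end{proof}

\section{Conclusion of the proof of Theorem \ref{thm1}}

Let $g\in\Omega$ and $\tau\in\SL_n(\Z)$. Put
$$\kappa=n^4+3n^3+2,\qquad L=T^{1/\kappa},\qquad D=L^{n^2},$$
and take $\eta$ and $S$ from Lemma \ref{exchange}. We shall show that
\begin{equation}\label{goal}
|F(\tau g)|^2\ll\beta(\mu)\,\frac{\log(2N)\log(2L)}{L}.
\end{equation}
Lemma \ref{pretrace}, applied to the single point $\tau g$, gives $|F(\tau g)|^2\ll\beta(\mu)$. We may therefore assume that $L/\log(2L)$ exceeds a large constant multiple of $\log(2N)$. Let $\cP$ be the set of primes $p\le L$ not dividing $2N\det S$. This excludes only $O(\log(2N)+\log(2L))$ primes, so $|\cP|\gg L/\log(2L)$ by Chebyshev's bound.

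Let $p,q\in\cP$ and $(M,\Z^n\gamma)\in\cX_{g,\eta}(a_p,a_q)$, where $d(g^{-1}\gamma g)\le\eta$. By \eqref{denom} the entries of $\gamma$ have the common denominator $a_p^{n-1}a_q\le D$. Lemma \ref{exchange} gives $\gamma S\gamma^\top=S$, so $\Z^n\gamma$ is $S$-integral. Thus $\cX_{g,\eta}(a_p,a_q)\subseteq\cX_S(a_p,a_q)$, and Proposition \ref{count} yields
$$\sum_{p,q\in\cP}\frac{|\cX_{g,\eta}(a_p,a_q)|}{(a_pa_q)^{n(n-1)/2}}\ll|\cP|+\sum_{\substack{p,q\in\cP\\p\ne q}}(a_pa_q)^{-n/2}\le|\cP|+\Big(\sum_{p\in\cP}\frac1p\Big)^2\ll|\cP|,$$
where the last step is the Cauchy--Schwarz inequality. Inserting this into Lemma \ref{basic} and recalling that $\eta^{-1}\asymp L^{n^2(n^2+n+2)}$, we obtain
$$|F(\tau g)|^2\ll\beta(\mu)\Big(\frac{L^{(n^4+3n^3)/2}}{T^{1/2}}+\frac1{|\cP|}\Big)\ll\beta(\mu)\,\frac{\log(2L)}L.$$
This proves \eqref{goal}. Since $\kappa<3n^4$ for $n\ge2$, we have $\log(2L)/L\ll T^{-1/(3n^4)}$, and \eqref{main} follows. Finally \eqref{main2} follows from \eqref{main} and \eqref{T}. \qed

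\end{document}
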